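\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{The critical dimension for unique continuation on RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

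\begin{document}

\begin{abstract}
We prove weak unique continuation for harmonic functions, eigenfunctions and caloric functions on every $\RCD(K,3)$ space, compact or not. We also show that all three statements fail in dimension four. In particular, there is a non-collapsed Ricci limit space, arbitrarily close to the round $S^4$, with an eigenfunction supported in a thin tube around a circle.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask in which dimensions a lower Ricci curvature bound forces unique continuation. Let $(X,\di,\m)$ be an $\RCD(K,N)$ space with $N<\infty$ and $\supp\m=X$. The equations we study are
\begin{align}
\Delta u-\p_tu&=0,\label{heat}\\
\Delta u+\lambda u&=0,\qquad\lambda\in\R.\label{eig}
\end{align}
Both are understood weakly, with compactly supported Lipschitz test functions.

\begin{Def}
\emph{Weak unique continuation} holds on $X$
\begin{itemize}
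\item for \eqref{heat}, if every solution $u\in W^{1,2}(X\times[0,T])$ which is zero on a non-empty open set is zero everywhere;
\item for \eqref{eig}, if the same is true of solutions $u\in W^{1,2}_{loc}(\Omega)$, for every $\lambda$ and every connected open $\Omega\subset X$.
\end{itemize}
\end{Def}

Deng and Zhao proved weak unique continuation for harmonic functions on $\RCD(K,2)$ spaces \cite{DZ1}, and for \eqref{heat} on compact $\RCD(K,2)$ spaces \cite{DZ2}. They also found collapsed $\RCD(K,4)$ spaces with solutions vanishing to infinite order at a single point, which leaves the weak property undecided. In higher dimensions the known positive results need additional regularity, such as an upper curvature bound \cite{DZ1} or a Lipschitz Riemannian structure on the regular set \cite{HL}. For metrics which are merely H\"older continuous, unique continuation fails in dimension three by the examples of Pli\'s, Miller and Mandache \cite{P,Mi,Ma}.

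Our first result, proved in Sections 2 and 3, gains one dimension and removes compactness.

\begin{Thm}\label{A}
Let $(X,\di,\m)$ be an $\RCD(K,N)$ space. Suppose that $N\le3$, or that $X$ has essential dimension at most $2$. Then weak unique continuation holds on $X$ for \eqref{heat} and \eqref{eig}.
\end{Thm}

In Sections 4 and 5 we show that no further dimension can be gained. Let $g_0$ be the round metric on $S^4$, and let $t$ be the $g_0$-distance from a great circle.

\begin{Thm}\label{B}
Let $\ep>0$ and $t_*\in(0,\pi/2)$. There is a continuous metric $\tilde g$ on $S^4$ such that
\begin{enumerate}
\item $|\tilde g-g_0|\le\ep$, and $\tilde g$ is a uniform limit of smooth metrics with $\Ric\ge3-\ep$;
\item $\tilde g$ has a non-zero $C^1$ eigenfunction which vanishes on $\{t\ge t_*\}$.
\end{enumerate}
For a second metric satisfying (1), there is a non-zero harmonic function on a connected neighborhood of $\{t\ge t_*\}$ which vanishes on $\{t\ge t_*\}$.
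\end{Thm}

\begin{Cor}\label{C}
Let $K\in\R$ and let $N\ge2$ be an integer. Weak unique continuation for \eqref{heat}, or for \eqref{eig}, holds on all $\RCD(K,N)$ spaces if and only if $N\le3$. The same is true in the class of compact non-collapsed spaces.
\end{Cor}

For real $N$, this settles all values except $3<N<4$. In that range we do not decide the case of essential dimension three.

Theorem \ref{A} rests on a Carleman estimate whose weight contains a potential of the Bochner measure of a harmonic chart. Adapting the weight to the problem at hand is an idea of Wolff \cite{W} and Koch--Tataru \cite{KT}, and dimension three is similarly special in Sawyer's theorem on Kato class potentials \cite{S}. In Theorem \ref{B} we absorb the error of an approximate solution into the coefficients, as in \cite{P,Mi}. The approximate solution is a sum of H\"ormander's quasimodes \cite{H}, made transverse in the spirit of Yomdin and Donaldson \cite{Y,Do}. The new ingredient there is a metric with almost round Ricci lower bound on which these quasimodes exist.

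\section{Three-ball estimate in harmonic charts}

Let $n$ be the essential dimension of $X$. Thus almost every point is regular, with tangent cone $\R^n$, and the tangent module has dimension $n$ \cite{BS}. If $n=N$ then $\m=c\mathcal H^n$ \cite{BGHZ}. In this section we assume that $K\le0$ and
\begin{equation}\label{dim}
n=2\qquad\text{or}\qquad n=N=3.
\end{equation}
Implicit constants depend only on $N$.

We use freely the doubling property, the Poincar\'e and Sobolev inequalities \cite{R,HK}, cutoff functions with bounded gradient and Laplacian \cite{MN}, and the second order calculus of \cite{G}. For $K\ge-1$ and bounded $t,r$ we also use the heat kernel and gradient estimates \cite{JLZ,J}
\begin{gather}
p_t(\cdot,y)+\sqrt t\,|\na p_t(\cdot,y)|\ls\m(B_{\sqrt t}(y))^{-1}e^{-\di(\cdot,y)^2/5t},\label{gauss}\\
\sup_{B_r}\,(|f|+r|\na f|)\ls\fint_{B_{2r}}|f|+r^2\sup_{B_{2r}}|\Delta f|.\label{grad}
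\end{gather}
For solutions of \eqref{eig} with $|\lambda|\le1$, the last term can be dropped.

Given a harmonic map $b$ from a ball to $\R^n$, put
\[
G^{ij}=\langle\na b^i,\na b^j\rangle,\qquad \mu^{ij}=\tfrac12\Delta G^{ij}-KG^{ij}\m,\qquad\mu=\textstyle\sum_i\mu^{ii}.
\]
By the Bochner inequality \cite{G}, $(\mu^{ij})$ is a positive semidefinite matrix of measures and $\mu\ge|\Hess b|^2\m$. We need the following standard form of almost splitting.

\begin{Lem}\label{split}
There are $R_0\ge1$ and $\ep_0>0$ with the following property. If $Kr^2\ge-\ep_0$ and $b:B_{R_0r}(x)\to\R^n$ is harmonic with $\fint_{B_{R_0r}(x)}|G-I|\le\ep_0$, then
\[
\big||b(y)-b(x)|-\di(x,y)\big|\le r/10\qquad\text{for }\di(x,y)\le r.
\]
If $n=N$, then $b$ maps $B_r(x)$ homeomorphically onto an open set containing $B_{r/2}(b(x))$.
\end{Lem}

\begin{proof}
Take $r=1$, and let $R_0\to\infty$ and $\ep_0\to0$ sufficiently fast. Any limit is an $\RCD(0,N)$ space carrying $n$ harmonic functions with orthonormal gradients \cite{AH}, so it splits off $\R^n$ \cite{ABS}. The other factor is a point, because essential dimension is lower semicontinuous \cite{Ki}. Hence $b$ converges to an isometry. The last claim then follows from the canonical Reifenberg theorem: a harmonic almost splitting map on an almost Euclidean non-collapsed ball is a bi-H\"older chart on a smaller ball \cite{CJN,BNS,HP}.
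\end{proof}

Fix $R=10^5R_0$. We call a harmonic map $b:B_R(p)\to\R^n$ a \emph{$\delta$-chart} if
\[
|K|\le\delta\le1,\qquad\fint_{B_R(p)}|G-I|\le\delta^{1/2},\qquad\mu(B_R(p))\le\delta\,\m(B_R(p)).
\]
For the rest of the section $b$ is a $\delta$-chart and $\m(B_1(p))=1$. By \eqref{grad}, $|\na b|\ls1$ on $B_{R/2}(p)$.

\begin{Lem}\label{pot}
On $B_{R/4}(p)$ we have $G=G'+V$, where $|G'-I|+|\na G'|\ls\delta^{1/2}$ and
\[
\fint_{B_r(x)}|\na V|\ls\delta+\int_r^{R/2}\frac{\mu(B_s(x))}{\m(B_s(x))}\,ds\qquad\text{for }x\in B_{200}(p),\ r\le R/20.
\]
\end{Lem}

\begin{proof}
Let $\sigma$ be the restriction of $\Delta G$ to $B_{R/2}(p)$, so that $|\sigma|\ls\mu+\delta\m$. Put $V=-\int_0^1P_t\sigma\,dt$, where $P_t$ is the heat semigroup. Then $\|V\|_{L^1}\ls\delta$, and $\Delta(G-V)=P_1\sigma=O(\delta)$ on $B_{R/2}(p)$. So \eqref{grad} gives the bounds on $G'=G-V$. By \eqref{gauss} and doubling,
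\[
\int_0^1|\na p_t(\cdot,y)|(z)\,dt\ls1+\int_0^1\frac{1_{\{\di(y,z)<s\}}}{\m(B_s(y))}\,ds.
\]
Now average over $z\in B_r(x)$ and integrate against $d|\sigma|(y)$.
\end{proof}

The next lemma says that $\mu$ cannot concentrate in codimension greater than two, down to scales which are exponentially small in $\delta^{-1/2}$.

\begin{Lem}\label{morrey}
There is $c_0>0$ such that the following holds if $L\ge1$ and $\delta L^2\le c_0$. For $x\in B_{200}(p)$ and $e^{-L}\le r\le400$,
\[
\fint_{B_r(x)}|G-I|\ls\delta^{1/2},\qquad\m(B_r(x))\approx r^n,\qquad\mu(B_r(x))\ls\delta r^{n-2},
\]
and $0.9\,r\le|b(y)-b(x)|\le1.1\,r$ whenever $\di(x,y)=r$.
\end{Lem}

\begin{proof}
Assume $b(x)=0$. Write $B_r=B_r(x)$, $E=G-I$ and $\Theta(r)=r^2\mu(B_r)/\m(B_r)$. Suppose that
\begin{equation}\label{boot}
\Theta\le A\delta\quad\text{on }[\varrho,R/2],\qquad\text{where }e^{-L}\le\varrho\le1.
\end{equation}
We prove the conclusions for $r\ge\varrho$ with constants independent of $A$, provided $c_0$ is small in terms of $A$. By doubling they give $\Theta\ls\delta$ on $[\varrho/2,\varrho]$. So for a large fixed $A$, \eqref{boot} propagates from $\varrho=1$ down to $e^{-L}$.

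By Lemma \ref{pot}, $r\fint_{B_r}|\na V|\ls A\delta$ for $\varrho\le r\le R/20$. Summing the Poincar\'e inequality over dyadic scales gives
\[
\fint_{B_r}|E|\ls\delta^{1/2}+A\delta L\ls\delta^{1/2}.
\]
Lemma \ref{split} now gives the bound on $|b(y)|$. In particular, if $\varrho\le r\le1$ and $f\in C_c^\infty(\{|\xi|<r\})$, then the restriction of $f(b)$ to $B_{10}$ is supported in $B_{2r}$. All integrals below are over $B_{10}$. Since $b$ is harmonic,
\begin{equation}\label{id1}
\int G^{ij}(\p_jf)(b)\,d\m=0.
\end{equation}

Let $\chi\ge0$ be a cutoff function on the unit ball of $\R^n$, equal to $1$ for $|\xi|\le1/2$. Put $F(\xi)=\chi(\xi)\xi$ and $v(r)=r^{-n}\int\chi(b/r)\,d\m\approx r^{-n}\m(B_r)$. By \eqref{id1},
\[
|rv'(r)|=r^{-n}\Big|\int(\dv F)(b/r)\,d\m\Big|=r^{-n}\Big|\int E^{ij}(\p_jF_i)(b/r)\,d\m\Big|\ls\delta^{1/2}v(r).
\]
As $\delta^{1/2}L\le1$, we get $\m(B_r)\approx r^n$. If $n=2$ we are done, since $\mu(B_r)\ls\delta$.

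Let $n=N=3$ and $J=\sqrt{\det G}$. By Lemma \ref{split} and the area formula,
\begin{equation}\label{id2}
\int J\,(\p_jf)(b)\,d\m=c\int_{\R^3}\p_jf=0.
\end{equation}
We use \eqref{id1} and \eqref{id2} as a substitute for the Bianchi identity. Let $\Delta_0$ be the Euclidean Laplacian and $\Psi^f=\frac12(\Delta_0f)I-D^2f$. Then
\[
2\int\Psi^f_{ij}(b)\,d\mu^{ij}=\int E^{ij}G^{kl}(\p_{kl}\Psi^f_{ij})(b)\,d\m-2K\int G^{ij}\Psi^f_{ij}(b)\,d\m.
\]
From the first integral on the right subtract $\int(JI-G)^{ij}(\p_{ij}\Delta_0f)(b)\,d\m$, which is zero. To first order in $E$, both integrands equal $(\frac12(\tr E)I-E)^{ij}\p_{ij}\Delta_0f$. So that integral equals $\int Q(E)\cdot D^4f(b)\,d\m$, where $Q$ is locally bounded, smooth near $0$, and vanishes to second order at $0$.

Let $E_r,V_r$ be the averages of $E,V$ on $B_{2r}$. By \eqref{id2} we may replace $Q(E)$ by
\[
\tilde Q=Q(E)-Q(E_r)\,J/\sqrt{\det(I+E_r)},
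\]
and $|\tilde Q|\ls|E_r||E-E_r|+|E-E_r|^2$. Here $|E-E_r|\ls\delta^{1/2}r+|V-V_r|$. Since $V$ is bounded, the Sobolev inequality with $N=3$ gives
\[
\fint_{B_{2r}}|V-V_r|^2\ls\fint_{B_{2r}}|V-V_r|^{3/2}\ls(A\delta)^{3/2}.
\]
Altogether,
\begin{equation}\label{bianchi}
\Big|\int\Psi^f_{ij}(b)\,d\mu^{ij}\Big|\ls r^3\|D^4f\|_\infty\big(\delta r+(A\delta)^{3/2}\big).
\end{equation}

We may assume that $\varrho$ is small. Take $f=\chi(\xi)(|\xi|^2+\varrho^2)^{1/2}$. It is a sum, over dyadic $r\in[\varrho,1]$, of functions supported in $\{|\xi|<r\}$ whose fourth derivatives are $O(r^{-3})$. So for this $f$ the left side of \eqref{bianchi} is $\ls\delta+L(A\delta)^{3/2}\ls\delta$. For $|\xi|\le1/2$, the eigenvalues of $\Psi^f$ are $f^{-1}-\varrho^2/(2f^3)$ and $\varrho^2/(2f^3)$. They are positive, and they are $\gtrsim\varrho^{-1}$ on $b(B_\varrho)$. For $|\xi|\ge1/2$ we have $|\Psi^f|\ls1$. Since $(\mu^{ij})\ge0$, it follows that $\mu(B_\varrho)\ls\delta\varrho$. The same argument applies to every larger $\varrho$.
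\end{proof}

We can now prove a three-ball estimate for a range of vanishing orders which is exponentially large in $\delta^{-1/2}$.

\begin{Pro}\label{three}
There are $c_1,c_2\in(0,1)$ and $T_0$ with the following property. Let $u$ solve \eqref{eig} on $B_R(p)$, with $|\lambda|\le1$ and $|u|\le1$. If $T\ge T_0$ and $\delta\log^2T\le c_1$, then
\[
\sup_{B_1(p)}|u|\le e^{-T}\quad\Longrightarrow\quad\sup_{B_4(p)}|u|\le e^{-c_2T}.
\]
\end{Pro}

\begin{proof}
Assume $b(p)=0$. Put $\tau=T/5$, $L=\log\tau$, $r_0=A/\tau$ and $\mathcal A=\{1/4<\di_p<100\}$. We will choose, in this order, $A$ large, a constant $M$ large, $c_1$ small and $T_0$ large.

\emph{The weight.} Let $w(\xi)=(|\xi|^2+r_0^2)^{(1-n)/2}$. Let $\Gamma$ be the smooth radial function on $\R^n$ with $\Gamma(0)=0$ and $\Gamma''+\Gamma'/r=w$. Since $w$ decreases, $\Gamma'/r\ge w/2$. So the trace of $D^2\Gamma$ on every $2$-plane is at least $w$. Explicitly, $r\Gamma'=\frac12\log(1+r^2/r_0^2)$ if $n=3$, and $r\Gamma'=(r^2+r_0^2)^{1/2}-r_0$ if $n=2$. Hence, for bounded $r$,
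\[
|\Gamma|\ls L^2,\quad|D\Gamma|\ls L(r+r_0)w,\quad|D^2\Gamma|\ls Lw,\quad|D^3\Gamma|+|Dw|\ls w/r_0.
\]
Define
\[
\phi(\xi)=\frac1{|\xi|}+M\!\int_{B_{200}(p)}\!\Gamma(\xi-b)\,d\mu,\qquad W(\xi)=c+M\!\int_{B_{200}(p)}\!w(\xi-b)\,d\mu,
\]
where $c>0$ is a small absolute constant. Summing Lemma \ref{morrey} over dyadic annuli, we find that on $b(\mathcal A)$ the second term of $\phi$ and its gradient are $O(M\delta L^2)$, and $W\ls1+M\delta\tau$. Thus $|D\phi|\approx1$, the vector $\nu=D\phi/|D\phi|$ is almost radial, and
\begin{equation}\label{small}
L^2W/\tau\ \text{ is as small as we wish.}
\end{equation}
The Hessian of $1/|\xi|$ has trace $|\xi|^{-3}$ on planes containing $\xi$. So on $b(\mathcal A)$ the matrix $H=D^2\phi$ satisfies
\begin{equation}\label{psc}
H(\nu,\nu)+H(\nu',\nu')\ge W\ \text{ for all unit }\nu'\perp\nu,\qquad|H|\ls LW.
\end{equation}
Put $q=\tr H+2H(\nu,\nu)-W$. Then $|q|\ls LW$ and $|Dq|\ls W\tau/A+L^2W^2$. From now on these functions are composed with $b$.

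\emph{The integral identity.} Let $\chi$ be a cutoff function which is supported in $\{1/3<\di_p<60\}$ and equals $1$ on $\mathcal A'=\{1/2\le\di_p\le50\}$. Put $v=e^{\tau\phi}\chi u$, $Z=\na\phi$ and
\[
f=e^{\tau\phi}\Delta(\chi u)=\Delta v+\tau^2|Z|^2v-\tau(2Zv+v\Delta\phi).
\]
Both $v$ and $\phi$ are Lipschitz with bounded Laplacian near $\supp\chi$, so their Hessians are in $L^2$ there. Integration by parts gives
\begin{equation}\label{rellich}
\begin{split}
-\int f\,(2Zv+qv)=\int\Big[&2\Hess\phi(\na v,\na v)+2\tau^2\Hess\phi(Z,Z)v^2\\
&+(q-\Delta\phi)(|\na v|^2-\tau^2|Z|^2v^2)\\
&+v\langle\na q,\na v\rangle+\tau(2Zv+v\Delta\phi)(2Zv+qv)\Big].
\end{split}
\end{equation}
Let $\zeta^i=\langle\na v,\na b^i\rangle$, so that $Zv=D\phi\cdot\zeta$. Since the tangent module has dimension $n$, we have $\big||\zeta|^2-|\na v|^2\big|\ls|G-I||\na v|^2$. Also $\Hess\phi=H_{ij}\,db^i\otimes db^j+\p_k\phi\Hess b^k$ and $\Delta\phi=G^{ij}H_{ij}$. Put
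\[
\mathcal E=|\Hess b|+LW|G-I|.
\]
Up to an error $O(\mathcal E)(|\na v|^2+\tau^2v^2)$, the first two lines of the integrand in \eqref{rellich} equal
\[
2H(\zeta,\zeta)+(2H(\nu,\nu)-W)|\zeta|^2+W\tau^2|D\phi|^2v^2.
\]
Split $\zeta$ into its components along and orthogonal to $\nu$. By \eqref{psc}, this expression is at least
\[
\tfrac12W|\zeta|^2+W\tau^2|D\phi|^2v^2-CL^2W(Zv)^2.
\]
The last term in \eqref{rellich} is at least $2\tau(Zv)^2-C\tau L^2W^2v^2$. By \eqref{small} we can absorb both negative terms. For $A$ large we can also absorb $v\langle\na q,\na v\rangle$.

Put $\mathsf e=e^{2\tau\phi}(|\na u|^2+\tau^2u^2)$. We have $f=-\lambda v+O(\mathsf e^{1/2})1_{\mathcal A\setminus\mathcal A'}$, and the contribution of $\lambda v$ is absorbed in the same way. We obtain
\begin{equation}\label{carl}
\int_{\mathcal A'}W\mathsf e\ls\int_{\supp\chi}\mathcal E\,\mathsf e+\int_{\mathcal A\setminus\mathcal A'}\mathsf e.
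\end{equation}

\emph{The error term.} Let $x\in\mathcal A$ and $B=B_{r_0}(x)$. Since $b$ is Lipschitz,
\[
\int_{r_0}^1\mu(B_s(x))s^{-n}\,ds\ls W(x)/M.
\]
So $\fint_B|\na G|\ls\delta^{1/2}+W(x)/M$ by Lemma \ref{pot}. Outside $S=\{|G-I|>1/2\}$ the $\na b^i$ form a frame, and the formula
\[
2\Hess b^k(\na b^i,\na b^j)=\langle\na b^i,\na G^{jk}\rangle+\langle\na b^j,\na G^{ik}\rangle-\langle\na b^k,\na G^{ij}\rangle
\]
gives $|\Hess b|\ls|\na G|$. The average of $G$ on $B$ is close to $I$, so the Poincar\'e inequality gives $\m(S\cap B)\ls r_0^2\mu(2B)$. By Cauchy--Schwarz,
\[
\fint_B1_S|\Hess b|\ls r_0\,\mu(2B)/\m(B)\ls W(x)/M.
\]
As $W\approx W(x)$ on $B$, we conclude that $\fint_B\mathcal E\ls(M^{-1}+\delta^{1/2}L)W(x)$.

By \eqref{grad} at scale $1/\tau$, we have $\mathsf e(x)\le C(A)\fint_{B_{r_0}(x)}\mathsf e$ on $\supp\chi$. Fubini's theorem then gives
\[
\int_{\supp\chi}\mathcal E\,\mathsf e\le C(A)(M^{-1}+\delta^{1/2}L)\int_{\mathcal A}W\mathsf e.
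\]
For $M$ large and $c_1$ small, \eqref{carl} becomes $\int_{\mathcal A'}\mathsf e\ls\tau\int_{\mathcal A\setminus\mathcal A'}\mathsf e$.

On $\mathcal A$ we have $\phi\le5$ everywhere, $\phi\le1/40$ where $\di_p\ge50$, and $\phi\ge1/6$ where $\di_p\le5$. Therefore
\[
\int_{B_5(p)}u^2\ls e^{-2T}+\tau^3e^{-\tau/3}\big(e^{10\tau-2T}+e^{\tau/20}\big),
\]
and \eqref{grad} completes the proof.
\end{proof}

\section{Weak unique continuation on $\RCD(K,3)$ spaces}

We keep the assumptions of Section 2. Call $x$ a \emph{flat point} of a solution $u$ of \eqref{eig} if, for some $\alpha>0$,
\[
\sup_{B_r(x)}|u|\le\exp(-\exp(r^{-\alpha}))\qquad\text{for all small }r.
\]
The set $\mathcal F$ of flat points is Borel, and it does not change if we rescale $u$ or $\di$. We propagate flatness along geodesics. Each use of Proposition \ref{three} lowers $\log T$ by a constant, so the task is to reach the end of a geodesic in a small multiple of $\log T$ steps.

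\begin{Lem}\label{chain}
There is $\delta>0$ with the following property. If $B_R(p)$ carries a $\delta$-chart and $u$ is a bounded solution of \eqref{eig} on it with $|\lambda|\le1$, then $\theta=\m(\mathcal F\cap B_1(p))/\m(B_1(p))$ satisfies $\theta(1-\theta)\le1/10$.
\end{Lem}

\begin{proof}
Assume $|u|\le1$. On $B_2(p)$ define
\[
f(x)^2=\delta+\sup_{r\le3}\mu(B_r(x))/\m(B_r(x)).
\]
The weak $(1,1)$ maximal inequality gives $\fint_{B_2(p)}f^{3/2}\ls\delta^{3/4}$. We apply the segment inequality (see \cite{D}) and the volume bound of Lemma \ref{morrey}. For some $\ell_0=\ell_0(N)\le1/R$ and all small $\delta$, at least $9/10$ of the pairs $(x,y)\in B_1(p)^2$ are joined by a unit speed geodesic $\gamma:[0,\ell]\to X$ with
\[
\ell\ge\ell_0,\qquad\|f\circ\gamma\|_{L^{3/2}}\le\delta^{1/4}.
\]
It suffices to show that, for such a pair, $x\in\mathcal F$ implies $y\in\mathcal F$.

For $r\le\ell_0$, let $a(t,r)$ be the integral of $f\circ\gamma$ over $[t-r,t+r]\cap[0,\ell]$. Then $a(t,r)\ls\delta^{1/4}r^{1/3}$. For $B=B_{Rr}(\gamma(t))$, the definition of $f$ and the Poincar\'e inequality give
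\[
r^2\big(|K|+\mu(2B)/\m(B)\big)\ls a(t,r)^2,\qquad\fint_B|G-G_B|\ls a(t,r),
\]
where $G_B$ is the average of $G$. Summing over dyadic radii gives $|G_B-I|\ls\delta^{1/4}$. Hence $r^{-1}G_B^{-1/2}b$ is a $Ca(t,r)^2$-chart centered at $\gamma(t)$ for the distance $\di/r$.

Let $L$ be large. Let $\varrho(t)$ be the largest $r\le\ell_0$ with $a(t,r)\le c/L$. For a small constant $c$, Proposition \ref{three} applies at $\gamma(t)$ at every scale $r\le\varrho(t)$ and for every $T\in[T_0,e^L]$. The function $\varrho$ is $1$-Lipschitz, and $\varrho\ge L^{-3}$ when $\delta$ is small. Also $1/\varrho\le1/\ell_0+CLf^*$, where $f^*$ is the one-dimensional maximal function of $f\circ\gamma$. Thus
\[
\int_0^\ell\frac{dt}{\varrho(t)}\ls1+\delta^{1/4}L.
\]

Since $x$ is flat, $|u|\le\exp(-e^L)$ on $B_{L^{-1/\alpha}}(x)$. We pass from this ball to $B_{\varrho(0)}(x)$ with $O(\log L)$ applications of Proposition \ref{three}. Then we move along $t_0=0$, $t_{i+1}=\min\{t_i+\varrho(t_i),\ell\}$, using
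\[
B_{\varrho(t_{i+1})}(\gamma(t_{i+1}))\subset B_{4\varrho(t_i)}(\gamma(t_i)).
\]
This takes at most $1+2\int_0^\ell\varrho^{-1}$ further applications. Each one replaces $T$ by $c_2T$. So if $\delta$ is small and $L$ is large, $T\ge e^{L/2}$ throughout. We conclude that $|u|\le\exp(-e^{L/2})$ on $B_{L^{-3}}(y)$ for all large $L$. Hence $y$ is flat.
\end{proof}

To globalize we use the following theorem, due to Colding and Naber \cite{CN} for Ricci limits.

\begin{Thm}(\cite{D})\label{deng}
Let $\gamma$ be a geodesic in an $\RCD(K,N)$ space. For $s,t$ in a compact subinterval of the interior of its domain, and for all small $r$, the pointed Gromov--Hausdorff distance between $B_r(\gamma(s))$ and $B_r(\gamma(t))$ is at most $Cr|s-t|^{\alpha}$. Here $C,\alpha>0$ and the bound on $r$ do not depend on $s,t$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume $K\le0$ and that $X$ is not a point. Consider first \eqref{eig}. If $n=1$ we pass to $X\times\R$, so we may assume \eqref{dim}.

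Suppose that $\mathcal F$ and its complement both have positive measure in a ball $B$ with $3B\Subset\Omega$. Almost every pair of points is joined by a geodesic which extends past both ends and almost all of whose points are regular \cite{CN,D}. Choose such a geodesic $\gamma$ from a density point of $\mathcal F\cap B$ to a density point of $B\setminus\mathcal F$.

By Theorem \ref{deng}, $(X,\di/r,\gamma(t))$ converges to $\R^n$ as $r\to0$, uniformly in $t$. By the splitting theorem, the normalized measures converge too. Approximate the Euclidean coordinates by harmonic functions \cite{AH}, and test $\Delta(G-I)$ against a cutoff function. This shows that, for small $r$, there is a $\delta$-chart for $\di/r$ at every $\gamma(t)$. The density of $\mathcal F$ in $B_r(\gamma(t))$ is continuous in $t$, and it passes from nearly $1$ to nearly $0$. This contradicts Lemma \ref{chain}.

So $\mathcal F$ has locally either zero or full measure. It contains the open set on which $u$ vanishes, and $\Omega$ is connected. Hence $u\equiv0$.

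Now let $u$ solve \eqref{heat} and vanish on $U\times(t_1,t_2)$, with $U$ open and non-empty. By uniqueness in the energy class, $u=P_tu_0$. Since $P_t$ is analytic, $P_tu_0=0$ on $U$ for all $t>0$. Let $\Pi$ be the spectral measure of $-\Delta$. By uniqueness of Laplace transforms, $\Pi(I)u_0=0$ on $U$ for every Borel set $I$.

For a ball $B$, the operator $1_B\Pi([0,\Lambda])$ is Hilbert--Schmidt by \eqref{gauss}. For every partition $\{I_j\}$ of $[0,\Lambda]$,
\[
\sum_j\|1_B\Pi(I_j)u_0\|\le\sum_j\|1_B\Pi(I_j)\|_{HS}\|\Pi(I_j)u_0\|\le\|1_B\Pi([0,\Lambda])\|_{HS}\|u_0\|.
\]
So $I\mapsto\Pi(I)u_0$ has a Radon--Nikodym density $u_\lambda\in L^2_{loc}(X)$ with respect to $\sigma(I)=\|\Pi(I)u_0\|^2$. For $\sigma$-almost every $\lambda$, as $I=[\lambda-\ep,\lambda+\ep]$ shrinks,
\[
\Pi(I)u_0/\sigma(I)\to u_\lambda,\qquad\Delta\Pi(I)u_0/\sigma(I)\to-\lambda u_\lambda\qquad\text{in }L^2_{loc}.
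\]
By the Caccioppoli inequality, $u_\lambda$ is a $W^{1,2}_{loc}$ solution of \eqref{eig}. It vanishes on $U$, so it is zero. Therefore $u_0=0$.
\end{proof}

\section{Ricci and Hessian estimates on a modified sphere}

In coordinates $(t,y,z)\in(0,\pi/2)\times S^1\times S^2$, the round metric is
\[
g_0=g_\parallel+g_\perp,\qquad g_\parallel=dt^2+\cos^2t\,dy^2,\qquad g_\perp=\sin^2t\,g_{S^2}.
\]
Fix $t_*$. From now on constants may depend on it. A tensor on $\{t_*/2\le t<t_*\}$ is called \emph{tame} if it and each of its derivatives are bounded by some power of $(t_*-t)^{-1}$, up to a constant. We will perturb $g_0$ and $t$ so that, in a sequence of layers, every level set has a very negative principal curvature at every point.

\begin{Pro}\label{metric}
There is $C_*=C_*(t_*)$ with the following property. For all $\ep>0$ and $t_3\in(t_*/2,t_*)$ there are a metric $g$ and a function $s$ on $\{t<t_*\}$, and a smooth function $\Lambda\ge0$ on $(0,t_*)$, such that:
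\begin{enumerate}
\item For $t\le t_3$ we have $g=g_0$, $s=t$ and $\Lambda(t)=0$. Everywhere, $|d(s-t)|\le\ep$.
\item The metric $g$ is smooth, $|g-g_0|\le\ep$ and $\Ric_g\ge3-\ep$. Extended by $g_0$, it is a uniform limit of smooth metrics $g_j$ on $S^4$ which obey the same bounds and equal $g$ on $\{t\le t_*-1/j\}$.
\item $g$, $s$ and $\Lambda(s)$ are tame, and $\int_0^s\Lambda\ge c/(t_*-t)$ near $t=t_*$.
\item Let $\nu=\na s/|\na s|$. At every point with $t\ge t_*/2$ there is a unit vector $\xi\perp\nu$ with
\[
\Hess_gs(\nu,\nu)+m\Hess_gs(\xi,\xi)\le C_*m-4\Lambda(s)\qquad\text{for all }m\ge1.
\]
\end{enumerate}
\end{Pro}

We start with a function whose Hessian has a negative direction outside tiny balls. Put $\kappa=10^{-3}$.

\begin{Lem}\label{profile}
Let $\Sigma=S^1$ or $S^2$, and let $\ell$ and $\rho/\ell$ be small. Let $P\subset\Sigma$ be a maximal $\ell$-separated set, and put $r=(\rho^2+\di(\cdot,P)^2)^{1/2}$ and $H=(\ell/r)^{1+\kappa}$. There is $a\in C^\infty(\Sigma)$ with $|a|\ls\ell^2$ and $|\na^ia|\ls_ir^{2-i}H$ for $i\ge1$, such that $\na^2a$ has an eigenvalue at most $-cH$ wherever $r\ge C_0\rho$. All constants are absolute.
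\end{Lem}

\begin{proof}
Let $\beta=1-\kappa$ and let $M$ be a large constant. Let $f(x)=e^{-Mx^\beta}$, multiplied by a fixed cutoff function equal to $1$ for $x\le2$ and to $0$ for $x\ge3$. Put $x_p=(\rho^2+\di(\cdot,p)^2)^{1/2}/\ell$ and $a=-\ell^2\sum_{p\in P}f(x_p)$. Boundedly many terms are non-zero at each point, which gives the upper bounds. For $x\le2$,
\[
f''=M\beta x^{\beta-2}(M\beta x^\beta+\kappa)f,\qquad f'/x=-M\beta x^{\beta-2}f.
\]

Suppose that all $x_p\ge1/4$. The terms with $x_p\le2$ contribute positively to $-\Delta a$, and the nearest $p$ contributes at least $cM^2e^{-M}$. The other terms contribute $O(M^2e^{-2^\beta M})$. So $\Delta a$ is at most a negative constant, while $H\approx1$.

Suppose that some $x_p<1/4$, and that $r\ge C_0\rho$ with $C_0$ large. The second derivative of $\ell^2f(x_p)$ along the geodesic from $p$ is at least $f''(x_p)/2\ge cM^2e^{-M4^{-\beta}}$. The other terms contribute $O(M^2e^{-M(3/4)^\beta})$. So the second derivative of $a$ is at most $-f''(x_p)/4\le-cH$.
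\end{proof}

\begin{proof}[Proof of Proposition \ref{metric}]
We work separately in each layer $t\in I_j=(t_*-\frac1j,t_*-\frac1{j+1})$, for $j\ge j_0$ with $j_0$ large. The notation $o(1)$ refers to $j\to\infty$. Every cutoff function of $t$ is compactly supported in $I_j$ and varies on the scale $j^{-2}$.

\emph{The construction.} Put $\eta=j^{-1000}$, $\ell=\eta^5$ and $\rho=\eta^{13}$, so that $j=\eta^{-\kappa}$. Lemma \ref{profile} on $S^2$ with parameters $(\ell,\rho)$ gives $a(z),r,H_z$. On $S^1$ with parameters $(\eta^2,\ell)$ it gives $b(y),r',H_y$. Set
\begin{gather*}
A=\max H_z=\eta^{-8(1+\kappa)},\qquad B=\max H_y=\eta^{-3(1+\kappa)},\qquad S=\sqrt{AB},\\
\theta_z=\rho A=\eta^{5-8\kappa},\qquad\theta_y=\ell B=\eta^{2-3\kappa}.
\end{gather*}
Then $|\na a|\ls\theta_z$ and $|b'|\ls\theta_y$. Let $\vartheta(t)$ be $j^2$ times a cutoff function, with $\int\vartheta\ge1/2$. Define
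\[
s=t+\vartheta(t)\big(a(z)+b(y)\big),\qquad g=g_0+h,\qquad h=h_1+h_2+h_3.
\]
The tensors $h_i$ involve large constants $C_1,C_2,C_3$, which are chosen in this order.

The Hessian of $a+b$ has a negative direction outside the \emph{core} $\{r\le C_0\rho,\ r'\le C_0\ell\}$. The tensor $h_1$ supplies one inside. Let $\varphi(y,z)$ be a cutoff function equal to $1$ on the core, supported in $\{r\le2C_0\rho,\ r'\le2C_0\ell\}$, and varying on the scales $\rho$ in $z$ and $\ell$ in $y$. In normal coordinates $z^1,z^2$ at the nearest point of the net, put
\[
h_1=C_1\rho S\,\vartheta\,\varphi\;dy\,\big(\sin(t/\rho)\,dz^1-\cos(t/\rho)\,dz^2\big).
\]

The tensors $h_2$ and $h_3$ spread the resulting negative curvature, first in $z$ and then in $y$. Let $q(z)=C_2j^2\rho S(r/\rho)^\kappa$ for $r\le\ell/4$, cut off on the scale $\ell$ so that it vanishes for $r\ge\ell/3$. Let $\Phi(t,y)$ be a cutoff function equal to $1$ on $\supp h_1$ and supported in $\{r'\le3C_0\ell\}$. Let $\Phi_1(t)\Phi_2(y)$ be one equal to $1$ on $\supp\Phi$ and supported in $\{r'\le4C_0\ell\}$. Both vary on the scale $\ell$ in $y$. Put
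\[
h_2=-\Phi q\,(g_\parallel+3\kappa^{-1}g_\perp),\qquad h_3=\Phi_1(t)w(y)g_0,
\]
where $w$ has mean zero and
\[
w''=-C_3Q\Big(\Phi_2-\fint_{S^1}\Phi_2\Big),\qquad Q=j^2\rho S(\ell/\rho)^\kappa\ell^{-2}\le\eta^{-2.52}.
\]
The exponents are chosen so that
\begin{equation}\label{mass}
Q\fint_{S^1}\Phi_2\ls Q\eta^3\le\eta^{0.48}.
\end{equation}
Hence $|w|+|w'|+|h|\ls\eta^{0.48}$.

All derivatives of $h$ and $s$ are bounded by powers of $j$. Let $\Lambda=c\vartheta$ on $I_j$, with $c$ a small constant. Let $g_j$ be obtained by omitting the layers $I_i$ with $i\ge j$. Then everything is clear except the Ricci bound and (4).

\emph{The Ricci curvature.} We have
\begin{equation}\label{ric}
\Ric_g=3g_0+\mathcal Lh+O\big(|h||\p^2h|+|\p h|^2+|\p h|+|h|\big),
\end{equation}
where $(\mathcal Lh)_{ik}=\frac12g_0^{lm}(\p_{il}h_{km}+\p_{kl}h_{im}-\p_{lm}h_{ik}-\p_{ik}h_{lm})$.

Where $r\le\ell/4$, the terms of $\mathcal Lh_2$ in which both derivatives fall on $q$ are, up to first order terms,
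\[
\tfrac12\Phi\big[(\Delta_{g_\perp}q)(g_\parallel+3\kappa^{-1}g_\perp)+2\na^2q\big].
\]
In the flat plane, $r=(\rho^2+|z|^2)^{1/2}$ satisfies $\Delta r^\kappa\ge\kappa^2r^{\kappa-2}$ and $\na^2r^\kappa\ge-\kappa r^{\kappa-2}$. So these terms are at least $c\,\Phi qr^{-2}g_0$. Since $\Phi\ge0$ and $|\p^2\Phi|\ls\ell^{-2}$, we have $|\p\Phi|\ls\Phi^{1/2}/\ell$. Thus the terms $\p\Phi\,\p q$ are bounded by $\frac c2\Phi qr^{-2}+Cq\ell^{-2}$. The remaining terms, including those with $r\ge\ell/4$, are $o(\Phi qr^{-2})+O(C_2Q)$. Therefore
\[
\mathcal Lh_2\ge\big(c\,\Phi qr^{-2}-CC_2Q\,\Phi_1\Phi_2\big)g_0.
\]
On $\supp h_1$ we have $|\p^2h_1|\ls C_1j^2S/\rho$ and $\Phi qr^{-2}\approx C_2j^2S/\rho$. So the positive term absorbs $\mathcal Lh_1$ when $C_2$ is large. By \eqref{mass},
\[
\mathcal Lh_3=-\Phi_1w''\big(dy^2+\tfrac12\cos^{-2}t\;g_0\big)+o(1)\ge\big(cC_3Q\,\Phi_1\Phi_2-o(1)\big)g_0.
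\]
For $C_3$ large we get $\mathcal Lh\ge(cD-o(1))g_0$, where $D=\Phi qr^{-2}+Q\Phi_1\Phi_2$. The same bounds give $|\p^2h|\ls D+1$ and $|\p h|^2=o(D+1)$. So the error in \eqref{ric} is $o(D+1)$, and $\Ric_g\ge3-o(1)$.

\emph{The Hessian of $s$.} Let $U=j^2S(r/\rho)^{\kappa-1}$ on $\supp\Phi$, and $U=0$ elsewhere. The derivatives $\p_th_1,\p_zh_1,\p_zh_2$ are $O(U)$. All other first derivatives of the $h_i$ are $o(1)$. Since $H_y\approx B$ on $\supp\Phi$, the definitions give
\begin{equation}\label{room}
\theta_y^2H_y+\theta_z^2H_z+U/H_z+U\theta_z/H_y\ls\eta^{0.9}.
\end{equation}
The metric has no $ty$ or $tz$ components, so
\[
\na^gs=(1+o(1))\p_t+O(\vartheta\theta_y)\p_y+O(\vartheta\theta_z)\p_z.
\]
Insert this in
\[
(\Hess_gs)_{ik}=(\Hess_{g_0}s)_{ik}-\tfrac12(\p_ih_{kl}+\p_kh_{il}-\p_lh_{ik})(\na^gs)^l+O(|h|).
\]
We find $\Hess_gs=\vartheta\mathcal M+\mathcal R+O(1)$, where
\begin{gather*}
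\mathcal M=\na^2a+b''dy^2+(\tfrac12+o(1))C_1S\varphi\,dy\,\omega,\qquad\omega=\cos(t/\rho)\,dz^1+\sin(t/\rho)\,dz^2,\\
\mathcal R_{tt},\mathcal R_{ty},\mathcal R_{yy}=O(\vartheta U\theta_z),\qquad\mathcal R_{yz},\mathcal R_{zz}=O(\vartheta U\theta_y),\qquad\mathcal R_{tz}=O(U).
\end{gather*}
Put $H=\min\{H_y,H_z\}\gtrsim1$. By \eqref{room},
\begin{equation}\label{nunu}
\Hess_gs(\nu,\nu)=O(1)+o(\vartheta H).
\end{equation}

Given $e=e^y+e^z$ tangent to $S^1\times S^2$ with $|e|\approx1$, the vector $\xi=e-(ds(e)/\p_ts)\p_t$ is orthogonal to $\nu$, and
\[
\Hess_gs(\xi,\xi)=\vartheta\big[\mathcal M(e,e)+O(U\theta_z+U\theta_y|e^z|)\big]+O(1).
\]
We choose $e$ as follows.
\begin{itemize}
\item If $r\ge C_0\rho$, take $e=e^z$ from Lemma \ref{profile}. The bracket is at most $-cH_z$, by \eqref{room}.
\item If $r'\ge C_0\ell$, take $e=\p_y$. The bracket is at most $-cH_y$, by \eqref{room}.
\item In the core, take $e=\p_y-\sqrt{B/A}\,e'$, where $e'$ is tangent to $S^2$, $|e'|\approx1$ and $\omega(e')=1$. Then $\mathcal M(e,e)\le(C-cC_1)B$, and the error is $o(B)$. For $C_1$ large, the bracket is at most $-B$.
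\end{itemize}
After normalizing $\xi$, we have $\Hess_gs(\xi,\xi)\le C-c\vartheta H$ in all cases. Finally $\vartheta(s)=\vartheta(t)+o(1)$. Together with \eqref{nunu}, this proves (4).
\end{proof}

\section{Failure of weak unique continuation on $\RCD(K,4)$ spaces}

\begin{proof}[Proof of Theorem \ref{B}]
Let $k$ be a large integer and $\lambda=k(k+3)$. The function $Y=\cos^kt\,\cos ky$ is an eigenfunction of $g_0$ with eigenvalue $\lambda$, and $|\na Y|\ge k\cos^kt\tan t$. We continue $Y$ by a function of size about $e^\psi$, where $\psi\to-\infty$ at $t=t_*$.

\emph{Step 1: the weight.} Put $f_0=\frac12\tan(t_*/2)$, $m_*=1+32f_0^{-2}$ and $C'=2C_*m_*+2$. Choose $t_*/2<t_0<t_1<t_2<t_3<t_*$ with $C'(t_*-t_0)\le\log2$. Take $g,s,\Lambda$ from Proposition \ref{metric} with $\ep/2$ in place of $\ep$. We may assume $\frac12\le|\na s|^2\le2$. Until the last step, all operators refer to $g$, and all estimates are on $\{t_0\le t<t_*\}$.

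Define $F$ by
\[
F''=(\Lambda-C')F',\qquad F'(t_0)=f_0,\qquad F(t_2)=-\log\cos t_2,
\]
and put $\psi=-kF(s)$ and $\tau=kF'(s)$. Then $F'\ge f_0/2$, so $m=1+\lambda/|\na\psi|^2$ lies in $[1,m_*]$. We have $\Hess\psi=-\tau(\Hess s+(\Lambda-C')ds^2)$. So Proposition \ref{metric}(4) gives
\begin{equation}\label{anti}
\Hess\psi(\nu,\nu)+m\Hess\psi(\xi,\xi)\ge\tau.
\end{equation}

By Proposition \ref{metric}(3), $\tau\gtrsim k\,e^{c/(t_*-t)}$. Hence every tame quantity is $\tau^{o(1)}$, meaning $O(\tau^\alpha)$ for each $\alpha>0$, uniformly in $k$. This applies to the derivatives of $g$ and $\log\tau$, and to $\tau^{-1}\na^i\psi$ for $i\ge1$. In particular, for any fixed $a\in\R$ and large $k$,
\begin{equation}\label{mono}
\tau^ae^\psi\ \text{ decreases in $t$ and tends to $0$ as }t\to t_*.
\end{equation}
On $[t_0,t_3]$ we have $F'<\tan t$. So $e^{-\psi}\cos^kt$ is exponentially large in $k$ on compact subsets of $[t_0,t_2)$, and exponentially small on compact subsets of $(t_2,t_3]$.

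We use the pointwise norms $\|f\|_l=e^{-\psi}\sum_{i\le l}|\na^if|$. Fix a large number $M$. Below, exponents denoted by $C$ do not depend on $M$, and $k$ is large in terms of $M$.

\emph{Step 2: quasimodes.} Let $p$ be a point with $t_1\le t(p)<t_*$, and write $\tau_p=\tau(p)$. We construct real functions $v_{p,1},\dots,v_{p,4}$, supported within distance $2\tau_p^{-1/3}$ of $p$, such that
\begin{equation}\label{qm}
\|v_{p,i}\|_l\ls\tau^l\quad(l\le3),\qquad\|(\Delta+\lambda)v_{p,i}\|_4\le\tau^{-M},
\end{equation}
and the matrix $V_p$ with columns $e^{-\psi(p)}\na v_{p,i}$ has a uniformly bounded inverse on $B_p=B_{\tau_p^{-3}}(p)$.

By a quadratic change of variables, choose coordinates $x$ centered at $p$ in which $g$ is Euclidean to first order, $e_1=-\nu$ and $e_2=\xi$. Put $\zeta=|\na s|(e_1+i\sqrt m\,e_2)$ at $p$, so that $\zeta\cdot\zeta=-\lambda/\tau_p^2$. By \eqref{anti} there is $\sigma\ge(1+m_*)^{-1}$ such that $A=\tau_p^{-1}\Hess\psi(p)-\sigma I$ satisfies $A_{11}+mA_{22}=0$. This identity is exactly the condition for the existence of a real symmetric matrix $B$ with
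\[
Be_1=-\sqrt m\,Ae_2,\qquad Be_2=Ae_1/\sqrt m,\qquad B_{il}=0\ \text{ for }i,l\ge3.
\]
Then $(A+iB)\zeta=0$.

The operator $\zeta\cdot\p$ maps homogeneous polynomials of degree $l+1$ onto those of degree $l$, with a bounded right inverse. So for any $J$ we can solve, one degree at a time, for polynomials $\phi=\zeta\cdot x+\frac12(A+iB)x\cdot x+O(|x|^3)$ and $a_0,\dots,a_J$ such that
\[
\langle\na\phi,\na\phi\rangle+\lambda/\tau_p^2\qquad\text{and}\qquad2\langle\na\phi,\na a_l\rangle+a_l\Delta\phi+\Delta a_{l-1}
\]
vanish to order $J$ at $0$. Here the product is complex bilinear, $a_{-1}=0$, and $a_l(0)=0$ for $l\ge1$. We may prescribe $a_0=1+O(|x|)$, or $a_0=x_3+O(|x|^2)$, or $a_0=x_4+O(|x|^2)$. All coefficients are $\tau_p^{o(1)}$.

Let $v$ be $e^{\psi(p)+\tau_p\phi}\sum_l\tau_p^{-l}a_l$, cut off at $|x|\approx\tau_p^{-1/3}$. On its support,
\[
\psi(p)+\tau_p\operatorname{Re}\phi\le\psi-c\tau_p|x|^2.
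\]
So $v$ satisfies \eqref{qm} when $J$ is large in terms of $M$. For the three choices of $a_0$, the vector $e^{-\psi(p)}\na v(p)$ equals $\tau_p(\zeta+o(1))$, $e_3+o(1)$ and $e_4+o(1)$. Take the real and imaginary parts of $v/\tau_p$ in the first case, and the real part of $v$ in the other two. Then $V_p(p)$ has a bounded inverse, and $V_p$ varies by $O(\tau_p^{-1})$ on $B_p$.

\emph{Step 3: an approximate solution with non-degenerate critical points.} Choose a locally finite set of points $p$ such that the balls $B_p$ cover $\{t_1\le t<t_*\}$ and the balls $\frac15B_p$ are disjoint. At most $\tau^{12}$ of the $v_{p,i}$ are non-zero at any point, and $\sum_p\tau_p^{-13}\ls1/k$. Let $\chi(t)$ equal $1$ for $t\le(t_2+t_3)/2$ and $0$ for $t\ge t_3$. Put
\[
u_0=\chi Y+\sum_{p,i}\alpha_{p,i}v_{p,i},
\]
where the $\alpha_p\in[-1,1]^4$ are independent and uniformly distributed. Then $\|(\Delta+\lambda)u_0\|_4\le\tau^{C-M}$.

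On $\mathcal D=\{t\le t_2:\cos^kt\ge\tau^{20}e^\psi\}$, which contains $\{t_0\le t\le t_1\}$, the term $Y$ dominates and
\begin{equation}\label{lower}
e^{-\psi}|\na u_0|\ge\tau^{-C}(1+\|u_0\|_3).
\end{equation}
Within distance $\tau^{-2}$ of the complement of $\mathcal D$, we have $\|u_0\|_3\le\tau^C$.

Consider a ball $B_p\not\subset\mathcal D$, and fix all coefficients except $\alpha_p$. On $B_p$,
\[
e^{-\psi(p)}\na u_0=V_p\,(\alpha_p-\Theta),
\]
where $\Theta:B_p\to\R^4$ does not depend on $\alpha_p$ and has $C^2$ norm at most $\tau_p^C$. Given a small $\delta>0$, call $\alpha_p$ \emph{bad} if there is a point of $B_p$ where $|\alpha_p-\Theta|\le\delta$ and the least singular value of $D\Theta$ is at most $\delta^{1/2}$.

Cover $B_p$ by $O(\delta^{-2})$ cubes of side $\delta^{1/2}$. Suppose that the condition on $D\Theta$ holds somewhere in a cube. Then its image lies within distance $\tau_p^C\delta$ of a three-dimensional disc of radius $\tau_p^C\delta^{1/2}$. So $\alpha_p$ is bad with probability at most $\tau_p^C\delta^{-2}\delta^{5/2}$. For $\delta=\tau_p^{-C}$ with $C$ large, this is at most $\tau_p^{-13}$.

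We can therefore fix coefficients none of which is bad. Then at each point outside $\mathcal D$, either $|\na u_0|$ or the least singular value of $\Hess u_0$ is at least $\tau^{-C}e^\psi$. Apply the inverse function theorem, using $\|u_0\|_3\le\tau^C$. It gives balls $O_c$ of radius $\tau(c)^{-C}$ about the critical points $c$ of $u_0$, such that the balls $4O_c$ are disjoint and \eqref{lower} holds outside $\bigcup O_c$, with a larger $C$.

\emph{Step 4: writing the error as a divergence.} We may assume that the radius of $O_c$ is at most $\tau(c)^{-3}$. So we can solve $(\Delta+\lambda)w_c=-(\Delta+\lambda)u_0$ in $4O_c$ with zero boundary values. Add $w_c$ to $u_0$, after multiplying it by a cutoff function equal to $1$ on $3O_c$. By the Schauder estimates, $\|w_c\|_5\le\tau^{C-M}$.

Let $t'=(t_0+t_1)/2$. Add also a multiple of a fixed non-negative bump function supported in $\{t'<t<(t'+t_1)/2\}$. Since $\lambda\ne0$, we can choose the multiple so that the resulting function $u$ satisfies $\int_{\{t<t_*\}}(\Delta+\lambda)u=0$. The previous error is supported at larger values of $t$, so \eqref{mono} controls this multiple. With $f=(\Delta+\lambda)u$, we now have
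\[
\|u-u_0\|_5+\|f\|_3\le\tau^{C-M},\qquad f=0\ \text{ on }\{t\le t'\}\cup\textstyle\bigcup3O_c.
\]

Write $d\mathrm{vol}_g=\mathcal J\,dt\,dy\,d\mathrm{vol}_{S^2}$ and put
\[
Z_0=\Big(\mathcal J^{-1}\int_t^{t_*}\mathcal Jf\,dt\Big)\p_t.
\]
Then $\dv Z_0=-f$, and $\|Z_0\|_3\le\tau^{C-M}$ by \eqref{mono}. The $3$-form $\iota_{Z_0}d\mathrm{vol}_g$ is closed on each $3O_c$, so the Poincar\'e lemma gives a primitive there. On $\{t_0\le t\le t'\}$ it is the pull-back of a form on $S^1\times S^2$ with integral zero, so it has a primitive there too.

Multiply these primitives by cutoff functions equal to $1$ on $2O_c$ and near $t=t_0$, respectively, and subtract the differentials of the products. This costs only a factor $\tau^C$. We obtain a smooth vector field $Z$ with
\[
\dv Z=-f,\qquad\|Z\|_2\le\tau^{C-M},\qquad Z=0\ \text{ on }\textstyle\bigcup2O_c\text{ and near }t=t_0.
\]
Extend $u$ by $Y$ and $Z$ by zero to $\{t\le t_0\}$.

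\emph{Step 5: absorbing the error.} Outside $\bigcup O_c$, put $e=\na u/|\na u|$ and $Z'=Z/|\na u|$, and define
\[
\mathsf A=I+Z'\otimes e+e\otimes Z'-\langle Z',e\rangle\,e\otimes e+\beta\,(I-e\otimes e).
\]
Here $\beta$ is the smooth function of $(e,Z')$ determined, for small $Z'$, by $\det\mathsf A=1$ and $\beta(e,0)=0$. Put $\mathsf A=I$ on the balls $O_c$. Then $\mathsf A\na u=\na u+Z$. The metric $\tilde g=g(\mathsf A^{-1}\cdot,\cdot)$ has the same volume form as $g$. Hence
\[
\Delta_{\tilde g}u=\dv(\na u+Z)=-\lambda u\qquad\text{on }\{t<t_*\}.
\]

By \eqref{lower}, $\tilde g-g$ and its first two derivatives are at most $\tau^{C-M}$. We now fix $M$ so that this is at most $\tau^{-1}$. Since $g$ is tame, the Ricci tensor changes by $\tau^{-1+o(1)}$. The same is true if $\tilde g-g$ is multiplied by a cutoff function $\chi_j(t)$ passing from $1$ to $0$ on $[t_*-2/j,t_*-1/j]$. So for large $k$, the smooth metrics $g_j+\chi_j(\tilde g-g)$ have $\Ric\ge3-\ep$ and lie within $\ep$ of $g_0$. They converge uniformly to $\tilde g$, extended by $g_0$. This proves (1). In particular, $(S^4,\di_{\tilde g},\mathcal H^4)$ is a non-collapsed $\RCD(3-\ep,4)$ space. Its Dirichlet energy is the usual one of the continuous metric $\tilde g$.

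By \eqref{mono}, $u$ and $\na u$ tend to zero as $t\to t_*$. So the extension of $u$ by zero is $C^1$ and solves \eqref{eig} weakly on $S^4$. It equals $Y$ for $t\le t_0$. This proves (2).

For the harmonic example, repeat the construction on $\{t\ge t_1\}$ with $\lambda=0$, $Y=0$ and $\mathcal D=\emptyset$. In Step 4, omit the bump function and the correction near $t_0$. Instead multiply $Z$ by a cutoff function equal to $0$ for $t\le t_2$ and to $1$ for $t\ge t_3$. Then $u$ is $\tilde g$-harmonic on the connected set $\{t>t_3\}$ and vanishes for $t\ge t_*$. It is non-zero by \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The case $N\le3$ is Theorem \ref{A}. After rescaling, Theorem \ref{B} gives a compact non-collapsed $\RCD(3,4)$ space with a non-zero eigenfunction vanishing on an open set.

Suppose that $u$ is such an eigenfunction, with eigenvalue $\lambda$, on a compact non-collapsed $\RCD(N-1,N)$ space. The spherical suspension is a compact non-collapsed $\RCD(N,N+1)$ space \cite{Ke}. Let $\theta$ be the suspension variable, and let $\alpha>0$ solve $\alpha(\alpha+N-1)=\lambda$. Then $(\sin\theta)^\alpha u$ is an eigenfunction with eigenvalue $\alpha(\alpha+N)$, and it vanishes on an open set. This gives examples for every integer $N\ge4$, and rescaling gives every $K$. Finally, each such eigenfunction gives the solution $e^{-\lambda t}u$ of \eqref{heat}, which vanishes on a fixed open set at all times.
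\end{proof}

\begin{Rem}
In essential dimension three, the hypothesis $N=3$ was used only in Lemma \ref{morrey}, to bound $\mu(B_r)$. The proof relies on the identity \eqref{id2}, which is not available for a weighted measure. This is why our argument does not reach $3<N<4$.
\end{Rem}

\end{document}
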